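# The mass range of complete collapse for white dwarfs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to one endpoint, the masses for which a spherical white dwarf can shrink to a point as a classical solution of the Euler–Poisson equations. Such a collapse exists if $M_{\rm Ch}\le M<M_{\rm GW}$, and is impossible if $M<M_{\rm Ch}$ or $M>M_{\rm GW}$. Here $M_{\rm Ch}$ is the Chandrasekhar mass and $M_{\rm GW}\approx1.045\,M_{\rm Ch}$ is the largest Goldreich–Weber mass. We also find the rate and the limiting profile of every complete collapse, with no smallness assumption.

## 1. Introduction

Let $r(t,x)$ be the radius enclosing the mass $x\in[0,M]$. A cold spherical white dwarf satisfies

$$r_{tt}+4\pi r^2\partial_xP(\rho)+\frac{x}{r^2}=0,\qquad \rho=\frac1{4\pi r^2r_x},\qquad P(\rho)=\int_0^\rho\frac{4s^{2/3}\,ds}{3\sqrt{1+s^{2/3}}}.\tag{1}$$

The equation is reversible, so we let $t>0$ denote the time *remaining* until collapse.

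**Definition.** A *complete collapse* of mass $M$ is a solution $r\in C^2((0,t_0]\times(0,M))$ of (1) with $r_x>0$ such that:

- $r$, $u=r_t$ and $\rho$ extend continuously to $(0,t_0]\times[0,M]$;
- $r(t,0)=0$ and $\rho(t,M)=0$;
- $R(t):=r(t,M)\to0$ as $t\downarrow0$.

Let $\mathscr S$ be the set of masses of complete collapses.

A *profile* is a solution of

$$w''+\frac2zw'+\pi w^3=\frac34b,\qquad w(0)>0,\quad w'(0)=0,\tag{2}$$

that has a first zero $z_0$. Its density is $w^3$ on $[0,z_0]$, and $z(x)$ denotes the radius enclosing the mass $x$.

For $b=0$ these are the Lane–Emden profiles. They are dilates of one another, have a simple zero, and have mass $M_{\rm Ch}$. For $b=2/9$ they are the Goldreich–Weber profiles. There is exactly one of each mass in an interval $(M_{\rm Ch},M_{\rm GW}]$ (Lemma 1). Numerically $M_{\rm GW}\approx1.045\,M_{\rm Ch}$ [GW]; we do not use this value.

### Previous results

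For the polytrope $P=\rho^{4/3}$, the functions $tz(x)$ and $t^{2/3}z(x)$ are exact solutions for $b=0$ and $b=2/9$ respectively [GW, Ma, FL]. The white-dwarf pressure has no scaling symmetry. For it, the energy bound of Cheng, Cheng and Lin [CCL] excludes complete collapse when $M<M_{\rm Ch}$.

The best existence result is due to Chen and Lin [CL]. They proved $(M_{\rm Ch},M_{\rm Ch}+\epsilon)\subset\mathscr S$ for some small $\epsilon>0$, and described the surface layer of their solutions. They left open whether $M_{\rm Ch}\in\mathscr S$, and whether every larger mass lies in $\mathscr S$ [CL, §2.4]. To my knowledge, no upper bound on the mass and no description of a general complete collapse were known, even for the polytrope.

### New results

Let $E$ be the conserved energy, including the electron rest energy (see §2).

**Theorem A (rigidity).** *Every complete collapse satisfies $M_{\rm Ch}\le M\le M_{\rm GW}$. Moreover, as $t\downarrow0$:*

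1. *If $M>M_{\rm Ch}$, then $R(t)\asymp t^{2/3}$ and $t^{-2/3}r(t,x)\to z(x)$ for every $x<M$, where $z$ is the Goldreich–Weber profile of mass $M$.*
2. *If $M=M_{\rm Ch}$, then $E>0$ and $r/t\to z$ in $L^2(0,M)$, where $z$ is the Lane–Emden profile with $\int z^2dx=2E$.*

**Theorem B (existence).** *Consider either of the following cases:*

- *(S) $z$ is a Goldreich–Weber profile of mass $M<M_{\rm GW}$, and $\lambda=t^{2/3}$;*
- *(C) $z$ is a Lane–Emden profile, and $\lambda=t$.*

*For every $N$ there is a complete collapse with $r=\lambda(t)z(x)(1+O(t^{1/2}))$ uniformly in $x$. The functions $r/x^{1/3}$ and $\rho$ are $C^N$ in $(t,x^{2/3})$ for $x<M$. The surface is a physical vacuum: with $\xi=(M-x)^{1/5}$, the functions $r$, $\rho/\xi^3$ and $(R-r)/\xi^2$ are positive and $C^N$ in $(t,\xi)$ near $\xi=0$.*

**Corollary.** $\ [M_{\rm Ch},M_{\rm GW})\subset\mathscr S\subset[M_{\rm Ch},M_{\rm GW}]$.

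The class of [CL, Definition 2.1] is contained in ours and contains the solutions of Theorem B for large $N$. So both questions of [CL] are answered in their own class. Collapse does occur at the Chandrasekhar mass, at a linear rate and with any positive energy. It does not occur for all larger masses: a star heavier than $M_{\rm GW}$ cannot shrink to a point without first forming a shock or another singularity.

The proof of Theorem A applies unchanged to $P=\rho^{4/3}$, for which $\mathscr S$ is therefore exactly $[M_{\rm Ch},M_{\rm GW}]$. For the white-dwarf pressure I do not decide the single mass $M_{\rm GW}$. Nothing is claimed about partial collapse, weak solutions or nonradial motion.

### Method

Theorem A uses Sundman's function from the $N$-body problem [Su] and a compactness argument modelled on the effective-flux identity [Li]. The main new ingredient is a pointwise inequality along sound waves (Lemma 2), which prevents the limit from having cavities.

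Theorem B follows the classical scheme of solving away from the singular time near an approximate solution [Me, CL]. We integrate (1) twice in $x$, so that the estimates involve only time derivatives. This requires neither matched asymptotics nor a local well-posedness theory.

## 2. Identities and profiles

Write $\|\cdot\|_2$ for the norm of $L^2(0,M)$. Put $G(\rho)=4\int_0^\rho\sqrt{1+s^{2/3}}\,ds$. Then $P=\rho G'-G$ and $(G-3P)'=4/\sqrt{1+\rho^{2/3}}$. We have

$$G\ge3\rho^{4/3},\qquad 0\le G-3P\le6\rho^{2/3},\qquad \rho^{4/3}-2\rho^{2/3}\le P\le\rho^{4/3}.\tag{3}$$

Set

$$K=\tfrac12\|u\|_2^2,\qquad W=\int_0^M\frac xr\,dx,\qquad E=K+\int_{\mathbb R^3}G(\rho)-W.$$

We use the sharp inequality [CCL, Theorem 3.1 and Lemma 5.1]: every density of mass $m$ satisfies

$$W\le3\,(m/M_{\rm Ch})^{2/3}\int_{\mathbb R^3}\rho^{4/3}.\tag{4}$$

Let $\ell=\|r\|_2$, $K_\perp=\frac12\|u-\dot\ell r/\ell\|_2^2=K-\frac12\dot\ell^2$, and $\mathcal D=\int_{\mathbb R^3}(G-3P)$. Multiply (1) by $u$ and by $r$, and integrate. The boundary terms vanish, so $E$ is constant and

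$$\tfrac12(\ell^2)''=K+E-\mathcal D,\qquad \dot Q=\dot\ell\,(K_\perp-\mathcal D),\quad\text{where }Q=\ell\,(\tfrac12\dot\ell^2-E).\tag{5}$$

Hölder's inequality with the weight $\ell^2+r^2$ gives $0\le\mathcal D\le6\int\rho^{2/3}\le C\ell$.

If $r=\lambda(t)f$ and $\lambda^2\ddot\lambda=-b$, then

$$\lambda(\lambda^2f_t)_t+4\pi f^2p_x+\frac x{f^2}-bf=0,\qquad p=\lambda^4P(\lambda^{-3}\varrho),\quad \varrho=\frac1{4\pi f^2f_x}.\tag{6}$$

The family (2) is studied in [GW, FL]. We prove the precise statement we need, using a comparison argument of Kwong's type [Kw].

**Lemma 1.** *Let $b=2/9$ and $w(0)=a$. There is $a_*>0$ such that $w$ has a zero if and only if $a\ge a_*$. The first zero is simple for $a>a_*$ and double for $a=a_*$. The mass $M(a)$ is continuous and strictly decreasing, and tends to $M_{\rm Ch}$ as $a\to\infty$.*

We define $M_{\rm GW}=M(a_*)$.

*Proof.* Put $\beta=3b/4$. The function $H=\frac12w'^2+\frac\pi4w^4-\beta w$ satisfies $H'=-2w'^2/z$. Suppose $w$ has a first zero $z_0$. Then $H>0$ on $[0,z_0)$. Every critical point there has $\pi w^3>4\beta$ and is a nondegenerate maximum. Hence $w'<0$ on $(0,z_0)$.

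*Step 1.* Let $v=w+zw'$. Its derivative $v'=z(\beta-\pi w^3)$ changes sign once, from negative to positive, and $v(z_0)\le0$. So $\{v>0\}$ is an interval starting at $0$. We claim that $v/w$ decreases on it.

Put $\theta=1-v/w$, $X=\pi z^2w^2$ and $Y=\beta z^2/w$. Then

$$z\theta'=\theta^2-\theta+X-Y,\qquad z(X-2\theta+\theta^2)'=2(1-\theta)(\theta-\theta^2+Y).$$

Thus $X\ge2\theta-\theta^2$ on the interval. The inequality $H>0$ says $Y<\theta^2/2+X/4$. Hence $z\theta'>\theta/2-\theta^2/4>0$, as claimed.

*Step 2.* Let $h=\partial_aw$ and $\mathcal L=\partial_z^2+\frac2z\partial_z+3\pi w^2$. Then $\mathcal Lh=0$, $\mathcal Lv=3\beta$ and $\mathcal Lw=\beta+2\pi w^3$. For regular $y$,

$$z^2(hy'-yh')=\int_0^zh\,\mathcal Ly\,s^2ds.\tag{7}$$

Taking $y=w$ and $z=z_0$ shows that $h$ has a first zero $z_1<z_0$.

Suppose $h$ has a next zero $z_2\le z_0$. Choose $\kappa>0$ so that $y=v-\kappa w$ has $\mathcal Ly(z_1)=0$. Since $\mathcal Ly$ is increasing, $h\mathcal Ly<0$ almost everywhere on $(0,z_2)$. Then (7) gives $y(z_1)<0<y(z_2)$. This contradicts Step 1. Hence $h<0$ on $(z_1,z_0]$.

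Taking $y=v$ in (7) and integrating by parts gives

$$z_0^3w'(z_0)h'(z_0)=\beta\int_0^{z_0}z^3h'\,dz.$$

The function $z^2h'$ decreases on $(0,z_1)$ and increases on $(z_1,z_0)$. If $h'(z_0)\le0$, the right side would be negative and the left side nonnegative. Therefore $h(z_0)<0<h'(z_0)$.

*Step 3.* Let $\mathcal A$ be the set of $a$ for which $w$ has a zero. It lies in $\{\pi a^3>4\beta\}$. As $a\to\infty$, the function $a^{-1}w(z/a)$ tends to a Lane–Emden profile. So $\mathcal A$ contains all large $a$, and $M(a)\to M_{\rm Ch}$.

The set $\mathcal A$ is closed. Indeed, a limiting solution without zeros would be nonincreasing with $H\ge0$. It would converge to $(\beta/\pi)^{1/3}$, which forces $H<0$ eventually.

Since $h(z_0)<0$, the set $\mathcal A$ contains a right neighbourhood of each of its points. Hence $\mathcal A=[a_*,\infty)$, and the zero at $a_*$ cannot be simple.

Conversely, suppose the zero is double, so that $w''(z_0)=\beta>0$. Decreasing $a$ slightly turns it into a small positive minimum, where $H<0$. The new solution has no zero, so $a=a_*$.

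Finally, $z_0$ is continuous in $a$, and $M'(a)=12\pi\int_0^{z_0}w^2hz^2dz=-4z_0^2h'(z_0)<0$ for $a>a_*$. ∎

## 3. An inequality along sound waves

In §§3–5, $r$ is a fixed complete collapse. Let $c_s=\sqrt{P'(\rho)}$ and $\sigma=\int_0^\rho\sqrt{P'(s)}\,ds/s$. Since $\rho P''/P'\le2/3$ and $P'\le\frac43\rho^{1/3}$, we have $3c_s\le\sigma\le4\sqrt3\,\rho^{1/6}$.

**Lemma 2.** *Let $L=(9xt^2/2)^{1/3}$. At every point of the star,*

$$u+\sigma\ \ge\ \Psi(t,r,x):=\frac rt-\frac{L^2}{3tr}.\tag{8}$$

*In particular,*

$$R(t)^2\le(9Mt^2/2)^{2/3}+Ct^2.\tag{9}$$

*Proof.* Along a characteristic $\dot x=c_s/r_x>0$, equation (1) gives

$$\dot r=u+c_s,\qquad \frac d{dt}(u+\sigma)=-\frac{2c_su}r-\frac x{r^2}.$$

As a function of three independent variables, $\Psi$ satisfies

$$\Psi_x\le0,\qquad \frac\Psi r\le\frac1t\le\Psi_r,\qquad \Psi_t+\Psi\Psi_r+\frac x{r^2}=-\frac{L^2(r-L)^2}{9t^2r^3}\le0.$$

Put $J=\Psi-u-\sigma$. Wherever $J>0$, these facts and $\sigma-c_s\ge2c_s$ give

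$$\dot J\le-\Psi_r(J+\sigma-c_s)+\frac{2c_s}r(\Psi-J-\sigma)\le-\frac Jt.$$

Suppose $tJ=\delta>0$ at some interior point. Follow its characteristic toward smaller $t$, on its maximal interval $(t_1,t_2]$. Either $t_1=0$ or $x\to0$. In both cases $r\to0$ as $t\downarrow t_1$.

Since $(tJ)'\le0$, we have $tJ\ge\delta$ on the whole interval. Hence

$$\dot r\le u+\sigma=\Psi-J\le\frac{r-\delta}t,$$

which is negative near $t_1$. This is impossible for a positive function tending to zero as $t\downarrow t_1$. So (8) holds.

At $x=M$, (8) says that $(R^2-L^2)/t^2$ is nondecreasing. This gives (9). ∎

## 4. Limits of nearly homologous motions

We rescale $r$ by (6) in one of two ways, with $0\le s\le1$:

- **(a)** $\lambda=\lambda_n\to0$ is constant and $t=t_n+\lambda_n^{3/2}s$. Put $(\alpha,b)=(0,0)$.
- **(b)** $\lambda=t^{2/3}$ and $t=t_ne^s$ with $t_n\to0$. Put $(\alpha,b)=(1/3,2/9)$.

The rescaled functions $f_n(s,x)$ solve

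$$f_{ss}+\alpha f_s+4\pi f^2p_x+x/f^2-bf=0.\tag{10}$$

We also regard $\varrho_n$ and $p_n$ as functions of $s$ and the radius $z=f_n$, extended by zero outside the star. Let $m_n(s,z)$ be the mass within radius $z$.

**Lemma 3.** *Suppose $k_n:=\iint|\partial_sf_n|^2dx\,ds\to0$. Along a subsequence, $m_n(0,z)\to m(z)$ for all $z>0$. Either $m$ is constant, or it is the enclosed-mass function of a profile with parameter $b$.*

*Proof.* Helly's theorem gives the limit $m$. Since $\|f_n(s)-f_n(0)\|_2^2\le k_n$, for $0<\delta<z$ we have

$$m_n(0,z-\delta)-k_n\delta^{-2}\le m_n(s,z)\le m_n(0,z+\delta)+k_n\delta^{-2}.\tag{11}$$

So $m_n(s,z)\to m(z)$ uniformly in $s$ at each continuity point of $m$.

Let $\phi(s,z)$ be supported in $0<s<1$, with $\phi/z^2$ bounded in $C^1$. Let $g(x)$ be Lipschitz. Multiplying (10) by $f^{-2}\phi(s,f)g(x)$ and integrating gives

$$4\pi\iint p_n\,\partial_z[\phi\,g(m_n)]\,dz\,ds=\iint\phi\,g\,\Big(\frac x{f^4}-\frac bf\Big)dx\,ds+e_n,\tag{12}$$

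where

$$e_n=\iint g\,\big\{(\alpha\phi-\phi_s)f^{-2}f_s-\partial_z(\phi/z^2)f_s^2\big\}\,dx\,ds\to0.$$

Below, $\chi(s)\ge0$ denotes a nonzero test function on $(0,1)$.

*Step 1: strong convergence.* Take $g=x$ and $\phi=\chi(s)\zeta(z)$, where $\zeta$ is nondecreasing, zero near $0$ and one for large $z$. Both terms on the left of (12) are nonnegative. Since $\partial_zm_n=4\pi z^2\varrho_n$, the product $p_n\varrho_n$ is bounded in $L^1_{\rm loc}((0,1)\times(0,\infty))$.

By (3), $\varrho_n^{4/3}-2\lambda^2\varrho_n^{2/3}\le p_n\le\varrho_n^{4/3}$. So we may assume that $\varrho_n\rightharpoonup\varrho$ in $L^{7/3}_{\rm loc}$ and $p_n\rightharpoonup p$ in $L^{7/4}_{\rm loc}$. Also $p_n-\varrho_n^{4/3}\to0$ in $L^{7/4}_{\rm loc}$. Then $m'=4\pi z^2\varrho$. In particular $\varrho$ is independent of $s$, $m$ is continuous, and $m_n\to m$ locally uniformly.

For compactly supported $\phi$, (12) with $g=1$ gives $p_z=\varrho\,(bz-m/z^2)$. With $g=x$ it then gives

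$$\lim\iint4\pi z^2p_n\varrho_n\phi=-\iint m\,(p\phi_z+p_z\phi)=\iint4\pi z^2p\varrho\,\phi.$$

Hence $(\varrho_n^{4/3}-\varrho^{4/3})(\varrho_n-\varrho)\to0$ in $L^1_{\rm loc}$. This quantity dominates $|\varrho_n-\varrho|^{7/3}$. So the convergence is strong and $p=\varrho^{4/3}$.

It follows that $w=\varrho^{1/3}$ is continuous on $(0,\infty)$ and

$$4w'=bz-m/z^2\qquad\text{on }\{w>0\}.\tag{13}$$

Thus $w$ solves the differential equation in (2) on that set. Assume from now on that $m$ is not constant. Let $(z_1,z_2)$ be a component of $\{w>0\}$.

*Step 2: there are no cavities.* Suppose $z_1>0$. Then $w(z_1)=0$ and $w'(z_1+)\ge0$. In case (a), this is impossible because $w$ decreases by (13).

In case (b), inequality (8) gives

$$\partial_sf_n+4\sqrt3\,\varrho_n^{1/6}\ge\frac{f_n^2-(9x/2)^{2/3}}{3f_n}.$$

Since $k_n\to0$, Step 1 and Fatou's lemma yield

$$4\sqrt3\,\varrho^{1/6}\ge\frac{z^2-(9m/2)^{2/3}}{3z}\qquad\text{on }\{\varrho>0\}.$$

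Letting $z\downarrow z_1$ gives $bz_1^3\le m(z_1)$. By (13), $w'(z_1+)=0$. So the function $H$ from Lemma 1 vanishes at $z_1$ and then strictly decreases. But $z_2<\infty$ by (9), and $w(z_2)=0$ gives $H(z_2)\ge0$. This is a contradiction. Hence $\{w>0\}=(0,z_2)$.

*Step 3: the centre is regular.* If $m(0+)>0$, then (13) gives $w\ge c/z$ near zero, and the mass is infinite. So $m(0+)=0$. Choose $z_*>0$ with $m(z_*)<M_{\rm Ch}/8$, and let $B$ be the ball of radius $z_*$.

Use (12) with $g=1$ and $\phi=\chi z^3\zeta(z)$, where $\zeta$ has compact support and equals one on $[0,z_*]$. The contributions from outside $B$ are bounded by Step 1. By (4), applied to the density inside $B$,

$$3\int\chi\int_Bp_n\le\int\chi\int_{\{f_n\le z_*\}}\frac x{f_n}\,dx+C\le\frac34\int\chi\int_B\varrho_n^{4/3}+C.$$

Since $p_n\ge\frac12\varrho_n^{4/3}-2\lambda^4$, we get $\varrho\in L^{4/3}(B)$. Hölder's inequality and (13) now give, successively,

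$$m=O(z^{3/4}),\qquad w=O(z^{-1/4}),\qquad m=O(z^{9/4}),\qquad w'=O(z^{1/4}).$$

So $w$ is regular at zero. The argument of Step 2 excludes $w(0)=0$. Thus $w$ is a profile. ∎

## 5. Proof of Theorem A

We first exclude slow collapse above the Chandrasekhar mass. The difficulty is that the mass might be spread over many scales.

**Lemma 4.** *Let $M>M_{\rm Ch}$. There is no sequence $t_n\to0$ with*

$$\sup_{t\le t_n}\ell=o(t_n^{2/3})\qquad\text{and}\qquad\int_0^{t_n}K\,dt=o(t_n^{1/3}).$$

*Proof.* Suppose there is one, and put $r_n(\tau,x)=t_n^{-2/3}r(t_n\tau,x)$. Then $\delta_n:=\sup_{\tau\le1}\|r_n\|_2^2\to0$ and $\kappa_n:=\int_0^1\|\partial_\tau r_n\|_2^2d\tau\to0$. The maximal inequality gives $\tau_n\in(0,\frac12)$ such that

$$\int_{\tau_n}^{\tau_n+h}\|\partial_\tau r_n\|_2^2\,d\tau\le C\kappa_nh\qquad(0<h\le\tfrac12).$$

*Choice of scale.* For $a\in2^{\mathbb Z}$, let $\mu(a)$ be the mass in $\{a<r_n(\tau_n)\le2a\}$. Then $\mu(a)\le\delta_n/a^2$, and $\sum_a\min(a,\delta_n/a^2)\to0$. So for large $n$ there is a largest $a'$ with $\mu(a')\ge a'$. Moreover $a'\to0$, and the mass outside radius $2a'$ tends to zero.

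Let $a\le a'$ be the largest dyadic number with $\mu(a/2)\le2\mu(a)$. It exists because $\mu\le M$. Put $\mu_n=\mu(a)$, so that $\mu_n\ge a'\ge a$. Define

$$f_n(s,x)=a^{-1}r_n(\tau_n+a^{3/2}s,x).$$

This is a rescaling of type (a). By construction,

$$\begin{gathered}k_n\le C\kappa_na=o(\mu_n),\qquad \mu(2^ja)\le2^{|j|}\mu_n\quad(j\ge-1),\\ M-m_n(0,2^j)\le2^{1-j}\mu_n+o(1)\quad(j\ge0).\end{gathered}\tag{14}$$

*Case 1: $\mu_n\ge c>0$ along a subsequence.* The limit $m$ in Lemma 3 is not constant, and $m(\infty)=M$ by (14). So $M$ is the mass of a Lane–Emden profile. This contradicts $M>M_{\rm Ch}$.

*Case 2: $\mu_n\to0$.* By (11) and (14), the following hold for all $s$:

- $\int_{\{f_n\ge0.6\}}f_n^{-4}dx\le C\mu_n$;
- the set $\{x:0.9\le f_n\le3\}$ has measure at least $\mu_n/2$ and lies in $[M/2,M]$;
- the set $\{x:0.6\le f_n\le0.9\}$ lies in an interval $I_n$ of length $C\mu_n$ that is independent of $s$.

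We use (12) with $\phi=\chi\zeta$, where $\zeta$ is nondecreasing and vanishes on $[0,0.6]$. Then

$$|e_n|\le C\|g\|_\infty(\sqrt{\mu_nk_n}+k_n)=o(\mu_n)\|g\|_\infty.$$

Let $\Omega=(0,1)\times(0.7,0.9)$. First let $\zeta$ rise from $0$ to $1$ on $[0.7,0.9]$, with $g=1$. This gives $\iint_\Omega\chi p_n\ge c\mu_n$. Next let $\zeta$ rise on $[0.6,0.7]$, with $g=\int_0^x\mathbf 1_{I_n}$. This gives $\iint_\Omega\chi p_n\varrho_n\le C\mu_n^2$. We also have $\iint_\Omega\chi\varrho_n\le C\mu_n$.

Since $p_n\le\varrho_n^{4/3}$, we have $p_n\le(p_n\varrho_n)^{1/4}\varrho_n^{3/4}$. Hölder's inequality gives $c\mu_n\le C\mu_n^{5/4}$, a contradiction. ∎

*Proof of Theorem A.* If $M<M_{\rm Ch}$, then (3) and (4) give $E\ge c\int\rho^{4/3}\ge c'/R(t)$, which is impossible.

**The case $M>M_{\rm Ch}$.** By (5), $U=\ell^2+C_0t^2$ satisfies $U''\ge2K$ for large $C_0$. So $U$ is nonnegative and convex with $U(0+)=0$, and

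$$2\int_0^tK\le U'(t)\le U(2t)/t.$$

Lemma 4 therefore gives $U\ge ct^{4/3}$ for small $t$. Hence $U'\ge U/t\ge ct^{1/3}$. Together with (9), this yields

$$\ell\asymp R\asymp t^{2/3},\qquad \dot\ell\ge ct^{-1/3}.$$

Thus $Q\ge c>0$ for small $t$. Integrating the second identity in (5) shows that $\int_0\dot\ell K_\perp\,dt<\infty$ and that $Q$ has a finite positive limit. So $(\ell^{3/2})'$ has a finite positive limit, and $t\dot\ell/\ell\to2/3$.

Put $f=t^{-2/3}r$ and $s=\log t$. Then

$$\|f_s\|_2^2\le4t^{2/3}K_\perp+o(1),\qquad \int_0t^{2/3}K_\perp\frac{dt}t\le C\int_0\dot\ell K_\perp\,dt<\infty.$$

So Lemma 3 applies to every sequence of type (b). Since $f$ is bounded and $\|f\|_2\ge c$, the limit $m$ is not constant and $m(\infty)=M$. Hence $M$ is the mass of a Goldreich–Weber profile, and $M\le M_{\rm GW}$.

By Lemma 1 this profile is unique, so the enclosed-mass functions converge along the whole family. Inverting them gives assertion 1.

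**The case $M=M_{\rm Ch}$.** By (3) and (4), $K\le E$. Since $K\not\equiv0$, we have $E>0$. By (5), $\ell^2$ is strictly convex near $t=0$, so $\dot\ell>0$ there.

Also $Q(0+)=0$ and $\dot Q\ge-C\ell\dot\ell$. Therefore $Q\ge-C\ell^2$, and

$$0\le K_\perp\le E-\tfrac12\dot\ell^2=-Q/\ell\le C\ell.$$

It follows that $\ell/t\to\sqrt{2E}$ and

$$\|\partial_t(r/\ell)\|_2=\sqrt{2K_\perp}/\ell\le Ct^{-1/2}.$$

This is integrable. So $r/t$ converges in $L^2$ to a nondecreasing function $z$ with $\|z\|_2^2=2E$.

Apply Lemma 3 in case (a) with $\lambda_n=t_n\to0$. Here $k_n\le2Et_n$. The limit $m$ is the distribution function of $z$, which is not constant. Thus $z$ is a Lane–Emden profile. ∎

## 6. An approximate solution

Fix a profile as in Theorem B. Put $D=t\partial_t$ and $d=M-x$. The first term of (6) equals $\varepsilon^2(D^2+\alpha D)f$, where

$$(\varepsilon^2,\alpha,b)=(1,\tfrac13,\tfrac29)\ \text{ in case (S)},\qquad(\varepsilon^2,\alpha,b)=(t,1,0)\ \text{ in case (C)}.$$

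From now on, $L^p$ refers to the measure $z^2dx$ on $(0,M)$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the product and norm of $L^2$. Let $S^\nu$ be the class of smooth functions of small $t>0$, with values in $L^\infty$, such that $\|D^j\psi\|_\infty=O(t^\nu)$ for every $j$. Put $S^\infty=\bigcap_\nu S^\nu$.

### 6.1 An integral equation

In (6), the specific volume $1/\varrho$ is

$$v_\lambda(p)=p^{-3/4}\Theta(p/\lambda^4),\qquad \Theta(y)=y^{3/4}/P^{-1}(y).$$

Regard $\Gamma=\rho P'/P$ as a function of $y=P(\rho)$. Since $\rho P''/P'\ge1/3$, we have $\Gamma\ge4/3$. Also $0<\Theta\le1$ and $y\Theta'/\Theta=3/4-1/\Gamma$.

Near zero, $P$ is $\rho^{5/3}$ times a positive analytic function of $\rho^{2/3}$. Near infinity, $P-\frac12\log\rho$ is $\rho^{4/3}$ times an analytic function of $\rho^{-2/3}$ that equals one at zero. Hence, for all $j\ge0$,

$$\Theta\asymp\min(1,y)^{3/20},\qquad |(y\partial_y)^j(\Theta-1)|+|(y\partial_y)^j(\Gamma-\tfrac43)|\le C_j\min(1,y^{-1/2}).\tag{15}$$

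Define

$$\mathsf P\eta=\frac1{4\pi}\int_x^M\frac\eta z\,dx',\qquad \mathsf Vv=\frac3{4\pi z^3}\int_0^xv\,dx',\qquad \partial\phi=\frac{4\pi}3(z^3\phi)_x.$$

Then $\partial\mathsf Vv=v$. Since $z^3\asymp x$, for bounded $\eta$ and $\phi=\mathsf Vv$ with $v$ integrable we have

$$\langle\eta,\phi\rangle=3\int\mathsf P\eta\;\partial\phi\,dx,\qquad|\mathsf P\eta|\le Cd\,\|\eta\|_\infty.\tag{16}$$

Write $f=z(1+\psi)^{1/3}$ and $F[\psi]=\varepsilon^2I[\psi]+F_0(\psi)$, where

$$I[\psi]=(1+\psi)^{-2/3}(D^2+\alpha D)(1+\psi)^{1/3},\qquad F_0(\psi)=\frac x{z^3}(1+\psi)^{-4/3}-b(1+\psi)^{-1/3}.$$

Equation (6), with $p=0$ at $x=M$, says $p=\mathsf PF[\psi]$. So it suffices to solve

$$\mathcal G[\psi]:=1+\psi-\mathsf V\,v_\lambda(\mathsf PF[\psi])=0.\tag{17}$$

Since the zero of $w$ is simple, $F_0(0)=-4w'/z\asymp1$. Hence $p_0:=\mathsf PF_0(0)=w^4\asymp d$ and $q:=-F_0'(0)\asymp1$. Also $\mathsf Vp_0^{-3/4}=1$.

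### 6.2 The linearization

Let $T\eta=\frac34\mathsf V(p_0^{-7/4}\mathsf P\eta)$. By (16), $\langle\eta,T\eta\rangle=\frac94\int p_0^{-7/4}(\mathsf P\eta)^2dx$. The kernel of $T$ with respect to $z^2dx$ is symmetric, and

$$T(x,y)\asymp\frac1{xy}\int_0^{\min(x,y)}(M-x')^{-7/4}dx'\le C\min(\omega(x),\omega(y)),\qquad\omega=x^{-1}d^{-3/4}.\tag{18}$$

Since $\omega\in L^{6/5}$, Young's inequality for integral operators gives bounded maps

$$T:L^2\to L^3,\qquad T:L^3\to L^6,\qquad T:L^6\to L^\infty.\tag{19}$$

Truncating the kernel and applying Schur's test shows that $T$ is compact on $L^2$. It is also self-adjoint, positive and injective.

In case (C), $q=\frac43F_0(0)$, so $Tq=1$. The operator $q^{1/2}Tq^{1/2}$ has a positive kernel and the positive eigenfunction $q^{1/2}$. By the Perron–Frobenius theorem, its norm on the orthogonal complement of $q^{1/2}$ is some $\vartheta<1$. Put $\Pi\phi=\langle q,\phi\rangle/\langle q,1\rangle$. We draw two consequences.

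First, if $\eta\in L^\infty$ and $\Pi\eta=0$, the Neumann series solves $\phi-T(q\phi)=\eta$ in $L^2$. By (19), $\|\phi\|_\infty\le C\|\eta\|_\infty$.

Second, for bounded $\phi=\mathsf Vv$, (16) and Cauchy–Schwarz give $\langle q\phi,\phi\rangle^2\le\langle q\phi,T(q\phi)\rangle\cdot4\int p_0^{7/4}(\partial\phi)^2dx$. Hence

$$\langle q\phi,\phi\rangle\le4\vartheta\int p_0^{7/4}(\partial\phi)^2dx\qquad\text{if }\Pi\phi=0.\tag{20}$$

### 6.3 Solving to infinite order

**Lemma 5.** *There is $\hat\psi$ with $\mathcal G[\hat\psi]\in S^\infty$, where $\hat\psi\in S^{1/2}$ in case (S) and $\hat\psi\in S^1$ in case (C).*

*Proof.* Put $\eta=\varepsilon^2I[\psi]$ and $p=\mathsf P(F_0(\psi)+\eta)$. Split $\mathcal G=\mathcal G_0(\psi,\eta)+\mathcal G_1(t,\psi,\eta)$, where

$$\mathcal G_0=1+\psi-\mathsf Vp^{-3/4},\qquad \mathcal G_1=\mathsf V\big[p^{-3/4}(1-\Theta(p/\lambda^4))\big].$$

By (16), $p/p_0$ is a smooth $L^\infty$-valued function of $(\psi,\eta)$ near zero in $L^\infty\times L^\infty$. So $\mathcal G_0$ is smooth there, vanishes at zero, and has linear part $\psi-T(q\psi)+T\eta$.

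By (15), $\mathcal G_1$ and each of its derivatives in $(\log t,\psi,\eta)$, taken in unit directions, are bounded pointwise by

$$C\,\mathsf V\big[d^{-3/4}\min(1,\lambda^2d^{-1/2})\big]\le C\min(\lambda,\lambda^2d^{-1/4}).\tag{21}$$

So they are $O(\lambda)$ in $L^\infty$ and $O(\lambda^2)$ in $L^1$.

*Case (S).* Let $\mathsf L=\frac13(D^2+\frac13D)-q$. We claim that for $\mathcal R\in S^\nu$ and $0<\nu'<\nu$, the equation $\phi+T\mathsf L\phi=\mathcal R$ has a solution in $S^{\nu'}$. For $y=\phi-\mathcal R$ it reads

$$\tfrac13(D^2+\tfrac13D)y+(T^{-1}-q)y=-\mathsf L\mathcal R.$$

The operator $T^{-1}-q$ is self-adjoint and bounded below, with compact resolvent. Expand in its eigenfunctions and use $\log t$ as time.

For all but finitely many modes, the Duhamel kernel is $3e^{-s/6}\sin(\omega_js)/\omega_j$ with $\omega_j$ real. It is bounded by $3se^{-s/6}$, and we integrate from $t=0$.

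For each remaining mode the operator factors into two terms $D-\kappa$. Increase $\nu'$ slightly so that it differs from each $\operatorname{Re}\kappa$. Invert $D-\kappa$ by integrating from $t=0$ if $\operatorname{Re}\kappa<\nu'$, and from a fixed positive time otherwise.

This gives $\|D^j\phi\|=O(t^{\nu'})$ for all $j$. Applying (19) three times to $\phi=\mathcal R-T\mathsf L\phi$ proves the claim.

Now $\mathcal G[0]\in S^{2/3}$ by (21). Suppose $\psi\in S^{1/2}$ and $\mathcal G[\psi]\in S^\nu$ with $\nu\ge2/3$. Solve $\phi+T\mathsf L\phi=-\mathcal G[\psi]$ with $\phi\in S^{\nu-1/6}$. Taylor's formula and (21) give $\mathcal G[\psi+\phi]\in S^{\nu+1/3}$.

*Case (C).* Suppose that

$$\psi\in S^1,\qquad\mathcal G[\psi]\in S^\nu,\qquad\Pi\mathcal G[\psi]\in S^{\nu+1},\qquad\nu\ge1.$$

By (21), this holds for $\psi=0$ and $\nu=1$. We raise $\nu$ by one in two steps.

First solve $\phi-T(q\phi)=-(1-\Pi)\mathcal G[\psi]$ with $\phi\in S^\nu$. Then $\mathcal G[\psi+\phi]\in S^{\nu+1}$. Rename $\psi+\phi$ as $\psi$.

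Next replace $1+\psi$ by $(1+a)(1+\psi)$, where $a(t)\in S^\nu$ is independent of $x$. This has three effects on $\mathcal G[\psi]$.

- The term $\mathcal G_0(\psi,0)$ is homogeneous of degree one in $1+\psi$. It changes by $a\,\mathcal G_0(\psi,0)$, which equals $a(\psi-T(q\psi))$ modulo $S^{\nu+2}$. The latter lies in $S^{\nu+1}$ and is annihilated by $\Pi$.
- Since $\eta\in S^2$, the term $\mathcal G_0(\psi,\eta)-\mathcal G_0(\psi,0)$ changes by $\frac t3(T1)(D^2+D)a$ modulo $S^{\nu+2}$.
- By (21), the change of $\mathcal G_1$ lies in $S^{\nu+1}$, and its image under $\Pi$ lies in $S^{\nu+2}$.

Since $\Pi T1>0$, integration from $t=0$ gives $a\in S^\nu$ with

$$\tfrac t3(\Pi T1)(D^2+D)a=-\Pi\mathcal G[\psi].$$

This completes the induction step.

In both cases the orders of the corrections tend to infinity. Borel summation gives $\hat\psi$. ∎

Define

$$\bar p=\mathsf PF[\hat\psi],\qquad\bar v=v_\lambda(\bar p),\qquad1+\bar\psi=\mathsf V\bar v,\qquad\bar\Gamma=\Gamma(\bar p/\lambda^4).$$

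Then $\bar\psi-\hat\psi=-\mathcal G[\hat\psi]\in S^\infty$. So $\mathcal R:=F[\bar\psi]-F[\hat\psi]\in S^\infty$. By (15) and (16), for $j\ge1$,

$$\bar p\asymp d,\qquad\bar v\asymp d^{-3/4}\min(1,d/\lambda^4)^{3/20},\qquad|D^j\log\bar p|+|D^j\log\bar v|+|D^j\bar\Gamma|\le C_j.\tag{22}$$

### 6.4 The quadratic form

For functions of the form $\mathsf Vv$ with $v=O(d^{-3/5})$, put

$$\|\phi\|_t^2=\|\phi\|^2+\int\frac{\bar p}{\bar v}(\partial\phi)^2dx,\qquad\bar A[h,\phi]=3\int\bar\Gamma\frac{\bar p}{\bar v}\,\partial h\,\partial\phi\,dx+\langle F_0'(\bar\psi)h,\phi\rangle.$$

Time derivatives of forms are taken with the arguments held fixed.

**Lemma 6.** *For a large constant $\Lambda$ and small $t$, the form $Z(\phi)^2=\bar A[\phi,\phi]+\Lambda\varepsilon^2\|\phi\|^2$ satisfies*

$$Z(\phi)^2\ge c\varepsilon^2\|\phi\|_t^2,\qquad|(D^j\bar A)[h,\phi]|\le C_jZ(h)Z(\phi)\quad(j\ge0).$$

*Proof.* By (22), $|(D^j\bar A)[h,\phi]|\le C_j\|h\|_t\|\phi\|_t$. In case (S), $Z\asymp\|\cdot\|_t$ for large $\Lambda$, and we are done.

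In case (C), $\bar p/p_0-1\in S^1$. Since $\bar\Gamma\ge4/3$ and $\Theta\le1$, we have $3\bar\Gamma\bar p/\bar v\ge4(1-Ct)p_0^{7/4}$. Also $F_0'(\bar\psi)=-q+O(t)$. So (20) gives

$$\bar A[\phi,\phi]\ge c\|\phi\|_t^2\qquad\text{if }\Pi\phi=0.$$

Let $\zeta=1+\bar\psi$, so that $\partial\zeta=\bar v$. By (16) and the homogeneity of $F_0$,

$$\bar A[\zeta,\phi]=\int(3\bar\Gamma-4)\,\bar p\,\partial\phi\,dx+\tfrac43\langle F[\hat\psi]-F_0(\bar\psi),\phi\rangle.$$

Here $F[\hat\psi]-F_0(\bar\psi)\in S^2$. By (15), $|D^j((3\bar\Gamma-4)\bar p)|\le C_jt^2\bar p^{1/2}$. Since $\int\bar v\,dx\le C$, every $D$-derivative of the right side is $O(t^2)\|\phi\|_t$.

For $j\ge1$, (15) also gives $|D^j\bar v|\le C_j\bar v\,(t+t^2\bar p^{-1/2})$, so $\|D^j\zeta\|_t\le C_jt$. Leibniz's rule now yields

$$|(D^j\bar A)[\zeta,\phi]|\le C_jt\|\phi\|_t\qquad(j\ge0).$$

Write $\phi=\phi^\perp+a\zeta$ with $\Pi\phi^\perp=0$, so that $|a|\le C\|\phi\|$. For large $\Lambda$, the bounds above give $Z(\phi)^2\ge c(\|\phi^\perp\|_t^2+ta^2)$. Decomposing both arguments in this way proves both assertions. ∎

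## 7. Proof of Theorem B

We seek $\psi=\bar\psi+g$. Put

$$\delta F=F[\bar\psi+g]-F[\bar\psi],\qquad\delta p=v_\lambda^{-1}(\bar v+\partial g)-\bar p.$$

Equation (17) becomes $\delta p=\mathsf P(\delta F+\mathcal R)$. By (15) and (22), we can write

$$\delta p=\bar p\,\Phi(t,x,\partial g/\bar v).$$

Here $\Phi(t,x,0)=0$ and $-\Phi_y\asymp1$, and all derivatives of $\Phi(t,x,y)$ in $(\log t,y)$ are bounded for $|y|\le1/2$.

**Discretization.** Divide $[0,M]$ into $n$ equal cells, and let $\mathbb E$ denote averaging over each cell. Let $X_n$ be the image under $\mathsf V$ of the functions that are constant on cells. Fix a smooth $\chi$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. The functions $\mathcal R_n=\chi(nt)\mathcal R$ are bounded in every $S^\nu$, uniformly in $n$.

We solve for $g(t)\in X_n$ in

$$\mathbb E\,\delta p=\mathbb E\,\mathsf P(\delta F+\mathcal R_n),\qquad g=0\ \text{ for }t\le1/n.\tag{23}$$

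By (16), this equation is equivalent to

$$\langle\delta F+\mathcal R_n,\phi\rangle-3\int\delta p\,\partial\phi\,dx=0\qquad\text{for all }\phi\in X_n.\tag{24}$$

The coefficient of $D^2g$ in $\delta F$ is $\varepsilon^2\mu$, where $\mu=\frac13(1+\bar\psi+g)^{-4/3}>0$. So (24) is a nondegenerate system of ordinary differential equations.

Fix an integer $J\ge9$ and put $k=J+8$. Define the pointwise quantities

$$\gamma_j=\sum_{i\le j}|D^ig|,\qquad\Sigma_j=\sum_{i\le j}\frac{|\partial D^ig|}{\bar v}.$$

They satisfy $\gamma_j\le\mathsf V(\bar v\Sigma_j)\le2\|\Sigma_j\|_\infty$. We work on the maximal initial subinterval of $(0,t_0]$ on which

$$\|\Sigma_J\|_\infty\le t^2.\tag{25}$$

All constants below are independent of $n$. Since $k+2\le2J+1$, a product of derivatives of $g$ of total order at most $k+2$ has at most one factor of order greater than $J$. The other factors are controlled by (25).

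**Step 1: the energy estimate.** Put $h=D^kg$, and apply $D^k$ to (24) with $\phi$ fixed. We obtain

$$\varepsilon^2\langle\mu D^2h,\phi\rangle+A[h,\phi]+B[\phi]=\langle e,\phi\rangle,\qquad|e|\le C\varepsilon^2\gamma_{k+1}+C_\nu t^\nu,$$

for every $\nu$. The term $e$ collects the lower inertial terms and the forcing. The symmetric form $A$ is the linearization at $\bar\psi+g$ of the terms containing $F_0$ and $\delta p$. The functional $B$ contains the rest of those terms, and involves $D^ig$ only for $i<k$.

The part of $A[h,\phi]+B[\phi]$ that is linear in $g$ is $\sum_i\binom ki(D^{k-i}\bar A)[D^ig,\phi]$. Each nonlinear term has an extra factor controlled by (25). By Lemma 6, it is bounded for some $i$ by

$$Ct^2\|D^ig\|_t\|\phi\|_t\le Ct\,Z(D^ig)Z(\phi).$$

The same reasoning applies after one more time derivative. Therefore

$$|(A-\bar A)[h,\phi]|\le Ct\,Z(h)Z(\phi),\qquad|(DA)[h,\phi]|\le CZ(h)Z(\phi),$$

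$$|B[\phi]|\le C\sum_{i<k}Z(D^ig)Z(\phi),\qquad|(DB)[\phi]|\le C\sum_{i\le k}Z(D^ig)Z(\phi).$$

As in [CL], we include the commutator $B$ in the energy:

$$\mathcal E=\tfrac12\varepsilon^2\langle\mu Dh,Dh\rangle+\tfrac12A[h,h]+B[h]+\tfrac12\Lambda\varepsilon^2\|h\|^2+\Lambda'\sum_{i<k}Z(D^ig)^2.$$

For large $\Lambda'$ and small $t_0$,

$$\mathcal E\asymp\varepsilon^2\|Dh\|^2+\sum_{i\le k}Z(D^ig)^2\ge c\varepsilon^2\|\gamma_{k+1}\|^2.$$

Take $\phi=Dh$. The $D$-derivative of the first three terms of $\mathcal E$ then equals

$$\tfrac12\langle D(\varepsilon^2\mu)Dh,Dh\rangle+\tfrac12(DA)[h,h]+(DB)[h]+\langle e,Dh\rangle.$$

The derivative of the last two terms is $O(\mathcal E)$ by Lemma 6. Hence

$$D\mathcal E\le C\mathcal E+C_\nu t^{2\nu-1},$$

with $C$ independent of $\nu$. Choose $2\nu-1>\max(C,7)$. Since $\mathcal E=0$ for $t\le1/n$, Gronwall's inequality gives $\mathcal E\le C't^7$. Thus $\|\gamma_k\|\le Ct^3$.

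**Step 2: pointwise bounds.** For $1\le j\le k-2$, the chain rule and (25) give

$$D^j\delta p=\Phi_y\frac{\bar p}{\bar v}\,\partial D^jg+O(\bar p\,\Sigma_{j-1}).$$

For $j=0$ the same holds with no error term and with $\Phi_y$ replaced by a mean value.

The functions $\partial D^ig$ are constant on cells. By (22), $\mathbb E(\bar p/\bar v)\ge c\,\mathbb Ed/\bar v$ pointwise. So (23) and induction on $j$ give

$$\Sigma_j\le C\,\frac{\mathbb E\,\mathsf P(\gamma_{j+2}+t^3)}{\mathbb Ed}\qquad(j\le k-2).\tag{26}$$

Insert this in $\gamma_j\le C\,\mathsf V(d^{-3/4}\Sigma_j)$. The resulting operator acting on $\gamma_{j+2}+t^3$ has kernel at most

$$\frac C{xy}\int_0^xd^{-3/4}\,\frac{\mathbb E\mathbf 1_{[0,y]}}{\mathbb Ed}\,dx'.$$

Since $\mathbb Ed\ge d/2$, the integral is at most $C\int_0^xd^{-7/4}dx'$. Since $\mathbb E$ is symmetric and $\mathbb E(d^{-3/4})\le4d^{-3/4}$, it is also at most $C\int_0^yd^{-7/4}dx'$. By (18), therefore,

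$$\gamma_j\le C\,T(\gamma_{j+2}+t^3).$$

Start from Step 1 and apply the three maps in (19). This gives $\|\gamma_{k-6}\|_\infty\le Ct^3$. Since $k-6=J+2$, (26) and (16) yield

$$\|\Sigma_J\|_\infty\le Ct^3.$$

This strictly improves (25) if $t_0$ is small, independently of $n$. So the solution $g_n$ of (23) exists on $(0,t_0]$ and satisfies (25) there.

**Step 3: the limit.** For $j\le J$ we have $|\partial D^jg_n|\le Ct^2d^{-3/4}$. By the Arzelà–Ascoli theorem, along a subsequence $D^jg_n\to D^jg$ locally uniformly on $(0,t_0]\times(0,M]$ for $j<J$. The limit satisfies $|D^jg|\le2t^2$. Put $\psi=\bar\psi+g$.

Fix $t$. By dominated convergence, the right side of (23) converges uniformly in $x$ to $\mathsf PF[\psi]-\bar p$. The functions $\bar p$ and $\bar v$ are continuous on $[0,M)$, and $\partial g_n$ is constant on cells. So the oscillation of $\delta p$ on the cell containing a given $x<M$ tends to zero. Hence

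$$\bar v+\partial g_n\to v_\lambda(\mathsf PF[\psi])$$

pointwise. Applying $\mathsf V$ and dominated convergence gives (17). Thus $r=\lambda z(1+\psi)^{1/3}$ solves (1) in integrated form, with $\psi=O(t^{1/2})$ and $F[\psi]\asymp1$.

**Step 4: regularity.** We have $\psi\in C^{J-2}((0,t_0];L^\infty)$. By (17), $\rho$ and $\psi$ are continuous in $x$.

For $x<M$, put $y=x^{2/3}$ and $r=x^{1/3}a$. The integrated equation gives

$$\partial_yP(\rho)=-\frac3{8\pi}\Big(\frac{a_{tt}}{a^2}+\frac1{a^4}\Big),\qquad a(t,y)^3=\frac3{4\pi}\int_0^1\frac{d\tau}{\rho(t,\tau^{2/3}y)}.$$

Near the surface it gives

$$\frac{P(\rho)}{\xi^5}=\frac5{4\pi}\int_0^1\tau^4\Big(\frac{r_{tt}}{r^2}+\frac x{r^4}\Big)(t,\tau\xi)\,d\tau,\qquad\partial_\xi(r^3)=-\frac{15}{4\pi}\,\xi\cdot\frac{\xi^3}\rho.$$

The integrand is positive because $F[\psi]\asymp1$. By the form of $P$ near zero, $\rho/\xi^3$ is a smooth positive function of $\xi$ and $P(\rho)/\xi^5$.

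Each pass through either pair of identities gains one spatial derivative and costs two time derivatives. Taking $J$ large in terms of $N$ gives the stated regularity. The last identity also shows that $(R-r)/\xi^2$ is regular and positive. Finally, $R(t)=\lambda z_0(1+O(t^{1/2}))\to0$. ∎

The Corollary follows from Theorems A and B and Lemma 1.
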